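\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\define}[1]{\textbf{\textsl{#1}}}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cx}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\gp}[3]{(#1\,|\,#2)_{#3}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the homotopy test beyond surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cx$ be a finite nonpositively curved square complex. When $\cx$ is a surface, one can decide in linear time whether a closed walk is contractible and whether two closed walks are freely homotopic. For general $\cx$, the classical algorithms take quadratic and exponential time respectively. We show that, under standard hypotheses, neither can be substantially improved. We construct a fixed $\cx$ on which the contractibility test is P-complete and has no $O(n^{2-\varepsilon})$ time algorithm unless the Strong Exponential Time Hypothesis fails, while the free homotopy test is PSPACE-complete. Free homotopy up to powers is undecidable on $\cx$. In particular, we obtain an automatic group with a P-complete word problem, which answers a question of Cai (1992), and a CAT(0) group whose shortest conjugators have exponential length. Negative curvature behaves very differently: we solve the word and conjugacy problems of every hyperbolic group in $O(\log n\log\log n)$ space, where the previous bound was $O(\log^2 n)$.
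\end{abstract}

\section{Introduction}

Deciding whether one closed curve can be deformed into another is among the oldest algorithmic questions in topology. On surfaces its complexity is settled. Lazarus and Rivaud~\cite{LR} gave linear time tests for contractibility and, in the orientable case, for free homotopy. Erickson and Whittlesey~\cite{EW} then simplified both tests with small cancellation theory. In these works the curves are first pushed onto a quadrangulation that is a nonpositively curved square complex. One may ask whether curvature alone explains why the tests are fast. There is some evidence for this, as linear time tests also exist for hyperbolic groups~\cite{DA,EH} and for special cube complexes~\cite{CGW}. For an arbitrary nonpositively curved square complex, however, the known bounds are those that follow from the automatic structures of Gersten and Short~\cite{GS1,GS2}: quadratic time for contractibility and exponential time for free homotopy. We give matching hardness results. Throughout the paper the complex or the group is fixed, and $n$ is the total length of the input walks.

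We start with the contractibility test. Our complex is built from Wang tiles. Kari and Papasoglu~\cite{KP} observed that tiles which are determined by any two adjacent sides define a nonpositively curved square complex (see also~\cite{GM,Wise}), and Lukkarila~\cite{Luk} simulated Turing machines by tilings of the plane with such tiles. For a homotopy test we need finite tilings whose whole boundary can be written down in advance. The main obstacle is that a row of such tiles has no obvious way to single out one cell of a long tape. We attach to the tape an auxiliary vector, its \emph{mask}, and show that one family of linear tiles can write any mask with predictable colours on the sides. The mask then tells the other tiles where to act. This leads to our first theorem:

\begin{theorem}[Contractibility test]\label{th:word}
There is a finite nonpositively curved square complex $\cx$ on which deciding whether a closed walk is contractible is P-complete under logspace reductions. If this test can be done in $O(n^{2-\varepsilon})$ time, with $0<\varepsilon\le 1$, then the satisfiability of circuits with $k$ inputs and size $s$ can be decided in time $2^{(1-\varepsilon/2)k}s^{O(1)}$, and the Strong Exponential Time Hypothesis~\cite{IP} is false.
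\end{theorem}

We next turn to free homotopy. Two freely homotopic closed geodesics bound a flat annulus, whose rows are no longer dictated by the input. This is now an advantage: the mask can take any value, so it can guess the next step of a computation, which the tiles only have to check.

\begin{theorem}[Free homotopy test]\label{th:conj}
On the same complex $\cx$, deciding whether two closed walks are freely homotopic is PSPACE-complete. Some pairs of conjugate elements of $\pi_1(\cx)$ of length at most $n$ only have conjugators of length $2^{\Omega(n)}$. Moreover, no algorithm decides whether two closed walks have freely homotopic positive powers.
\end{theorem}

Both constructions take place in flat regions of the universal cover. We finally consider hyperbolic groups, which have no large flat regions. As their time complexity is optimal, the remaining question is how much memory the tests need. Cai~\cite{Cai} placed their word problem in $\mathrm{NC}^2$ and Lohrey~\cite{Loh} in LogCFL, and both results give $O(\log^2 n)$ space. Logarithmic space suffices for linear groups~\cite{LZ}, hence for surfaces. But hyperbolic groups need not be linear~\cite{Kap} nor, according to a recent preprint~\cite{OAI}, residually finite. We use no representation of the group and obtain:

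\begin{theorem}[Negative curvature]\label{th:hyp}
The word problem and the conjugacy problem of every hyperbolic group can be solved deterministically in $O(\log n\log\log n)$ space.
\end{theorem}

We follow Cai in splitting the word along a balanced tree. Each block is represented by a quasigeodesic obtained by cutting and pasting, in the spirit of Holt, Lohrey and Schleimer~\cite{HLS}. The new step is to express the position of each cut by polynomials of polylogarithmic degree, which we evaluate with the interpolation method of Cook and Mertz~\cite{CM}.

Theorems~\ref{th:word} and~\ref{th:conj} also bear on group theory. The group $\pi_1(\cx)$ is biautomatic and CAT(0), and it has a $C(4)$--$T(4)$ small cancellation presentation. Cai~\cite{Cai} asked whether an automatic group can have a P-complete word problem. Lohrey~\cite{Loh} constructed such an automatic monoid, and Theorem~\ref{th:word} settles the question for groups. It also shows that the exponent of the quadratic algorithm for automatic groups~\cite{Eps} is conditionally optimal. By Theorem~\ref{th:conj}, conjugacy in these classes of groups cannot in general be decided in polynomial time unless $\mathrm P=\mathrm{PSPACE}$, and the classical exponential bound on the length of conjugators is attained. We know of no earlier example attaining it; see~\cite{BRS} for a survey of conjugator length.

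\paragraph{Organization of the paper.}
Section~\ref{sec:back} collects the facts we need on square complexes, tiles and hyperbolic groups. Theorems~\ref{th:word} and~\ref{th:conj} are proved in Sections~\ref{sec:word} and~\ref{sec:conj}. Section~\ref{sec:hyp} is independent of these two sections and proves Theorem~\ref{th:hyp}.

\section{Background}\label{sec:back}

Our references are Bridson and Haefliger~\cite{BH} for curvature and Epstein et al.~\cite{Eps} for automatic groups.

\paragraph{Walks and words.}
After contracting a spanning tree, the closed walks of a finite connected complex become words in generators of its fundamental group. The contractibility test is then the word problem, and the free homotopy test is the conjugacy problem. We write $|g|$ for the word length of a group element $g$. A \define{rotation} of a word is a cyclic permutation of it. Space always means the work space of a Turing machine with read-only input.

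\paragraph{Square complexes.}
A complex of unit squares is \define{nonpositively curved} if no vertex link has a cycle of fewer than four edges. Its universal cover is then CAT(0), and we shall use three properties of CAT(0) spaces~\cite[II.1.4, II.2.11, II.2.13]{BH}.
\begin{itemize}
\item Local geodesics are geodesics.
\item A geodesic quadrilateral with angle sum at least $2\pi$ bounds a flat convex quadrilateral (Flat Quadrilateral Theorem).
\item Two geodesic lines that stay at bounded distance bound a flat convex strip (Flat Strip Theorem).
\end{itemize}

The fundamental group of a finite nonpositively curved square complex is biautomatic~\cite{GS1,NR}, so its word problem is solvable in quadratic time~\cite[Thm.~2.3.10]{Eps}. If two words $u,u'$ of length at most $n$ are conjugate, there is a conjugating word each prefix of which conjugates $u$ to an element of length $O(n)$~\cite{GS2}. A shortest conjugator thus has length $2^{O(n)}$. It can be guessed letter by letter in polynomial space, so the free homotopy test is in PSPACE by Savitch's theorem. Only the lower bounds in Theorems~\ref{th:word} and~\ref{th:conj} remain to be proved.

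\paragraph{Tiles.}
Let $A$ and $Q$ be disjoint finite sets of horizontal and vertical colours. A \define{tile} is a square whose bottom and top sides are directed rightwards and coloured in $A$, and whose left and right sides are directed upwards and coloured in $Q$. In a tiling, the colours of common sides must agree. A \define{row} is a tiled rectangle of height one. It is \define{closed} if its left and right sides have the same colour.

A tile set is \define{deterministic} if no two distinct tiles agree on two adjacent sides. Identifying all the sides of the same colour, and all the vertices, gives a square complex. Its group $G$ is generated by $A\cup Q$, with a relation $aq'=qa'$ for each tile with bottom $a$, top $a'$, left side $q$ and right side $q'$. The link of the vertex is bipartite, since each corner joins a horizontal and a vertical half-edge. The directions of these half-edges tell which of the four corners of a tile it is, so determinism says that the link has no double edge. The complex is therefore nonpositively curved. Sending $A$ to $1$ and $Q$ to $0$ defines a morphism $G\to\mathbb Z$, so conjugate words of $A^+$ have equal lengths.

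\begin{lemma}\label{lem:tilings}
Let $G$ be the group of a deterministic tile set, and let $u,u'\in A^+$ and $v\in Q^+$.
\begin{enumerate}
\item We have $uv=vu$ in $G$ if and only if some tiled rectangle reads $u$ on its bottom and top, and $v$ on its left and right.
\item The bottom and top of a closed row are conjugate. Conversely, if $g^{-1}ug=u'$, there are words $u=u_0,\dots,u_k$, with $k\le|g|$ and $u_k$ a rotation of $u'$, such that any two consecutive words are, in some order, the bottom and top of a closed row.
\end{enumerate}
\end{lemma}
\begin{proof}
A tiling yields the stated identity by multiplying the relations of its tiles. For the converses we work in the universal cover. Two distinct half-edges at a vertex make an angle $\pi$ if they are both horizontal or both vertical, and at least $\pi/2$ otherwise. Hence the paths spelling words of $A^+$ or $Q^+$ are geodesics.

Note that a flat rectangle or strip bounded by edges is a union of squares. Indeed, its intersection with an open square is closed in that square, and it is open by invariance of domain. These squares form a grid. As opposite sides of a tile have the same kind and direction, kinds and directions propagate along the grid.

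If $uv=vu$, the two paths spelling these words from a common vertex form a quadrilateral with four angles of at least $\pi/2$. It bounds a flat rectangle, which gives the required tiling.

If $g^{-1}ug=u'$, consider the line spelling $\cdots uuu\cdots$ through the vertex $1$ and the line spelling $\cdots u'u'u'\cdots$ through $g$. The element $u$ translates both lines, so they bound a $u$-invariant flat strip of some width $k\le|g|$. In each of its $k$ layers of squares, all the vertical edges point the same way. One period of a layer is thus a closed row, possibly seen upside down.
\end{proof}

\paragraph{Hyperbolic groups.}
Let $d$ be the metric of a Cayley graph with respect to a finite symmetric generating set. The \define{Gromov product} is $\gp abz=\frac12(d(z,a)+d(z,b)-d(a,b))$. It satisfies
\begin{equation}\label{eq:sum}
\gp abz+\gp zba=d(a,z).
\end{equation}
For a hyperbolic group we can fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim and, for all points,
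\begin{equation}\label{eq:four}
\gp abz\ge\min\{\gp acz,\gp cbz\}-\delta .
\end{equation}
Two applications of \eqref{eq:four} give the following.
\begin{itemize}
\item \textbf{(exchange Property)} Suppose that $\gp abz\le s$, and that each of the pairs $a,a'$ and $b,b'$ either consists of equal points or has product larger than $s+2\delta$ at $z$. Then $\gp{a'}{b'}z\le s+2\delta$.
\end{itemize}
The \define{shortlex} word of a group element is the lexicographically first of its shortest representatives. In a hyperbolic group these words form a regular language~\cite{Eps}.

\section{The contractibility test}\label{sec:word}

We now describe the tiles of $\cx$. They come in several \define{families}, each with its own private set of vertical colours. Any two adjacent sides include a vertical one, so determinism can be checked family by family.

The horizontal colours are $A=\F_p\times\Delta$, where $p\ge5$ is a prime and $\Delta=\F_2\sqcup\Gamma$. The finite set $\Gamma$ and the prime $p$ will be fixed in Section~\ref{sec:conj}. We write a word of $A^N$ as a pair $(m,c)$, where $m\in\F_p^N$ is its \define{mask} and $c\in\Delta^N$ its \define{data}.

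\subsection{Loading a mask}

The \define{loading} family has vertical colours $\F_p$. For all $x,q\in\F_p$ and $c\in\Delta$ it contains the tile with
\[
\text{bottom }(x,c),\qquad\text{left }q,\qquad\text{top }(x-q,c),\qquad\text{right }x+q .
\]
As $p$ is odd, any two adjacent sides determine $x$, $q$ and $c$. (This is an affine automaton of the kind known to generate lamplighter groups~\cite{BDR}.) The \define{unloading} family is a copy of the loading family with top and bottom exchanged.

\begin{lemma}\label{lem:load}
Let $N$ be a power of $p$ and let $m\in\F_p^N$. We can compute in $O(\log N)$ space colours $q_1,\dots,q_N$ with the following property. For every $c\in\Delta^N$ there is a stack of $N$ closed rows of loading tiles, with side colours $q_1,\dots,q_N$, whose bottom is $(0,c)$ and whose top is $(m,c)$.
\end{lemma}
\begin{proof}
Index coordinates from $0$ to $N-1$. Let $S$ be the operator $(Sy)_j=\sum_{i<j}y_i$, let $R=I-S$, and let $\one$ be the all-ones vector. A loading row with left colour $q$ and bottom mask $y$ has top mask $Ry-q\one$. It is closed exactly when the entries of $y$ sum to zero. Starting from the zero mask, the mask after $t$ rows is therefore
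\[
y_t=-\sum_{i<t}q_{t-i}\,R^i\one .
\]
Put $b_k=S^k\one=\bigl(\binom jk\bigr)_{0\le j<N}$. The entries of $b_k$ sum to $\binom N{k+1}$, which vanishes in $\F_p$ for $k\le N-2$. For $t<N$ the vector $y_t$ lies in the span of $b_0,\dots,b_{N-2}$. So the $N$ rows are closed, whatever their left colours.

By Newton's formula, $m=\sum_{k<N}\beta_kb_k$ with $\beta_k=\sum_{j\le k}(-1)^{k-j}\binom kj m_j$. Since $b_k=(I-R)^k\one$, we obtain $y_N=m$ by setting
\[
q_{N-i}=(-1)^{i+1}\sum_{k<N}\binom ki\beta_k,\qquad 0\le i<N .
\]
The binomial coefficients are computable modulo $p$ in logarithmic space by Lucas' theorem.
\end{proof}

Taking the corresponding unloading rows in reverse order brings the mask back to zero, even if the data have changed in between.

\subsection{Evaluating circuits}

The next two families only involve data in $\F_2$. The \define{gate} family has vertical colours $\F_2^2$. It has one tile for each bottom $(x,c)$ and each left side $(s_1,s_2)$:
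\[
\begin{array}{c|c|c}
x&\text{top}&\text{right}\\\hline
1&(1,c)&(s_1+c,\ s_2)\\
2&(2,c)&(s_1,\ s_2+c)\\
3&(3,\ c+1+s_1s_2)&(s_1,\ s_2)\\
\text{other}&(x,c)&(s_1,\ s_2)
\end{array}
\]
Either horizontal side reveals $x$, and in each line of the table one horizontal and one vertical side determine the tile. The \define{test} family has a single vertical colour. It has one tile with bottom and top both equal to $(x,c)$ for each $(x,c)\in\F_p\times\F_2$ other than $(3,0)$. It is also deterministic.

A \define{circuit} of size $s$ has wires $1,\dots,s$. The first wires are the inputs, every other wire is the NAND of two distinct earlier wires, and the last wire is the output. Any Boolean circuit takes this form, with a constant factor increase in size, once the constants $0$ and $1$ are supplied as two more inputs.

\begin{proposition}\label{prop:circuits}
Given strings $\alpha_1,\dots,\alpha_a\in\F_2^k$ and circuits $C_1,\dots,C_b$ with $k$ inputs and size at most $s$, we can compute words $u\in A^+$ and $v\in Q^+$, of lengths $O(as)$ and $O(bs^2)$, such that
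\[
uv=vu\ \text{ in }\pi_1(\cx)\iff C_j(\alpha_i)=1\ \text{ for all }i,j .
\]
The computation takes logarithmic space and $(a+b)s^{O(1)}$ time.
\end{proposition}
\begin{proof}
Let $N$ be the least power of $p$ with $N\ge2s$. A \emph{block} consists of cells $1,\dots,N$, and wire $i$ is stored twice, in cells $i$ and $N+1-i$. Let $u(\alpha)\in A^N$ have zero mask, the bits of $\alpha$ in the cells of the input wires, and zero data elsewhere.

Suppose that wire $\ell$ is the NAND of wires $i$ and $j$. To \emph{execute} this gate, we load the mask equal to $1$, $2$ and $3$ on both cells of $i$, $j$ and $\ell$ respectively, and to $0$ elsewhere. We then apply the gate row with left colour $(0,0)$, and unload the mask. Let $c_i,c_j$ be the values stored for the two wires. The gate row reaches cell $\ell$ with colour $(c_i,c_j)$ and keeps this colour past cell $N+1-\ell$. It therefore adds $1+c_ic_j$ to both cells of $\ell$. It then meets the second cells of $i$ and $j$, which reset its colour to $(0,0)$. So all the rows involved are closed, and their side colours do not depend on the data.

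For a circuit $C$, we first execute its gates in order. We next load the mask equal to $3$ on the cells of the output and to $0$ elsewhere, apply a test row, and unload. We finally execute the gates in reverse order, which erases their values as in Bennett's method~\cite{Ben}. Let $v(C)\in Q^+$ be the sequence of left colours of these $O(sN)$ rows. By Lemma~\ref{lem:load} it is computable from $C$ in logarithmic space. If $C(\alpha)=1$, we have described a tiled rectangle with horizontal sides $u(\alpha)$ and vertical sides $v(C)$.

Put $u=u(\alpha_1)\cdots u(\alpha_a)$ and $v=v(C_1)\cdots v(C_b)$. If all the $C_j(\alpha_i)$ equal $1$, the $ab$ rectangles fit together and $uv=vu$. Conversely, if $uv=vu$, Lemma~\ref{lem:tilings} gives a tiled rectangle with bottom $u$ and left side $v$. By determinism it follows the above description, row after row. Since no test tile has bottom $(3,0)$, every output is $1$.
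\end{proof}

\subsection{End of the proof of Theorem~\ref{th:word}}

With $a=b=1$, Proposition~\ref{prop:circuits} reduces the circuit value problem, which is P-complete~\cite{Lad}, to the contractibility of $uvu^{-1}v^{-1}$.

For the second statement we use the splitting technique of Williams~\cite{Wil}. Let $C$ have $k$ inputs and size $s$, and divide its inputs into two halves. Let the $\alpha_i$ be all the assignments of the first half, followed by the two constants. For each assignment $\beta_j$ of the second half, let $C_j$ compute the negation of $C(\cdot,\beta_j)$. The walk $uvu^{-1}v^{-1}$ has length $O(2^{k/2}s^2)$, and it is contractible if and only if $C$ is unsatisfiable. An $O(n^{2-\varepsilon})$ test thus decides satisfiability in time $2^{(1-\varepsilon/2)k}s^{O(1)}$.\qed

\section{The free homotopy test}\label{sec:conj}

\subsection{Simulating local rules}

A \define{local rule} is a partial map $\rho$ from $\Gamma^3$ to $\Gamma$. It sends a word $c\in\Gamma^N$ to the word $\rho(c)$ whose $j$-th letter is $\rho(c_{j-1},c_j,c_{j+1})$, with indices modulo $N$, provided all these letters are defined. We shall fix three local rules on an alphabet $\Gamma=\Gamma_1\sqcup\Gamma_2$: a rule $\rho_1$ on $\Gamma_1$, and rules $\rho_2,\rho_3$ on $\Gamma_2$. A \define{move} replaces $c$ by $\rho_i(c)$, or $\rho_i(c)$ by $c$.

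Choose the prime $p\ge|\Gamma|^3$ and an injection $(x,y,z)\mapsto[xyz]$ of $\Gamma^3$ into $\F_p$. Each rule $\rho$ gives a family with vertical colours $\Gamma^2$. For every $(x,y,z)$ in the domain of $\rho$, it contains the tile with
\[
\text{bottom }([xyz],y),\quad\text{left }(x,y),\quad\text{top }([xyz],\rho(x,y,z)),\quad\text{right }(y,z).
\]
The mask alone determines the tile, so the family is deterministic even though $\rho$ need not be invertible. These three families complete the tile set of $\cx$.

\begin{proposition}\label{prop:moves}
Let $c,c'\in\Gamma^N$. If $g$ conjugates $(0,c)$ to $(0,c')$, then at most $|g|$ moves transform $c$ into a rotation of $c'$. Conversely, if $N$ is a power of $p$ and some sequence of moves transforms $c$ into a rotation of $c'$, then $(0,c)$ and $(0,c')$ are conjugate.
\end{proposition}
\begin{proof}
Consider the closed rows given by Lemma~\ref{lem:tilings}. Every tile has its two data letters both in $\F_2$ or both in $\Gamma$, so no gate or test row occurs. Loading and unloading rows preserve the data. In a closed row of a rule $\rho$ with bottom data $b$, the vertical colours force the $j$-th tile to be the one of $(b_{j-1},b_j,b_{j+1})$. Its top data is thus $\rho(b)$. This proves the first statement.

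Conversely, suppose that $\rho(b)$ is defined. By Lemma~\ref{lem:load} we can load the mask $([b_{j-1}b_jb_{j+1}])_j$ over the data $b$. We then apply one closed row of $\rho$ and unload the mask. So $(0,b)$ and $(0,\rho(b))$ are conjugate. Rotations are conjugations too.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th:conj}}

\paragraph{Hardness and long conjugators.}
By padding, some PSPACE-complete language is decided in linear space by a deterministic one-tape machine $M_1$. We may assume that $M_1$ accepts some word of each length, that it runs for at least $2^{|x|}$ steps on input $x$ (it can start by counting in binary), and that it blanks its tape before accepting. Let $\rho_1$ be a rule, total on $\Gamma_1$, that performs one step of $M_1$ on its configurations and fixes the halting ones.

Given $x$, take a power $N=O(|x|)$ of $p$ that exceeds the space bound by at least two. Let $c_x$ and $c_{\mathrm{acc}}$ be the initial and accepting configurations of length $N$. For $c\in\Gamma_1^N$, let $\tau(c)\le\infty$ be the least $t$ such that $\rho_1^t(c)$ is a rotation of $c_{\mathrm{acc}}$. Since $\rho_1$ fixes these rotations, a move preserves the finiteness of $\tau$ and changes a finite value by at most one. By Proposition~\ref{prop:moves}, the words $(0,c_x)$ and $(0,c_{\mathrm{acc}})$ are conjugate if and only if $M_1$ accepts $x$. This proves PSPACE-hardness. When $x$ is accepted, every conjugator has length at least $\tau(c_x)\ge2^{|x|}=2^{\Omega(N)}$.

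\paragraph{Homotopy of powers.}
Let $M_2$ be a deterministic machine with a one-way infinite tape and an undecidable acceptance problem. The letters of $\Gamma_2$ have two tracks. The first track is never modified. For an input $x$ it will hold a power of the word $\pi={\triangleright}\,x\,\square\cdots\square$, padded with at least one blank so that $|\pi|$ is a power of $p$. The second is the work track. Its symbols include a blank, a start mark and a symbol $\top$.

The rule $\rho_2$ is defined only where the work track is blank or carries a start mark over $\triangleright$, and it erases these marks. The rule $\rho_3$ is total on $\Gamma_2$ and leaves a blank work track blank. It turns each start mark into a wall and launches there a copy of $M_2$. This copy reads its input from the first track and works in the cells up to the next wall, freezing forever if it runs out of room. A copy that accepts writes $\top$. This symbol is never erased, and at each step it overwrites the work track of the neighbouring cells.

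Let $c$ and $c'$ have first track $\pi$, and work tracks filled with blanks and with $\top$ respectively. Conjugate positive powers of $(0,c)$ and $(0,c')$ have the same length, hence the same exponent $k$.

Suppose that $M_2$ accepts $x$, and let $k$ be a large power of $p$. We undo $\rho_2$ to put a single start mark on $c^k$, and iterate $\rho_3$ until we reach $c'^k$. By Proposition~\ref{prop:moves} the $k$-th powers are conjugate.

Suppose now that $M_2$ does not accept $x$, and fix any $k\ge1$. Call a word \emph{safe} if its first track is a rotation of $\pi^k$ and none of its iterates under $\rho_3$ contains $\top$. Applying or undoing $\rho_3$ preserves safety. So does applying or undoing $\rho_2$, because every word with such a first track in the domain or image of $\rho_2$ is safe. As $c^k$ is safe and no rotation of $c'^k$ is, the $k$-th powers are not conjugate. Hence the two walks have freely homotopic positive powers if and only if $M_2$ accepts $x$.\qed

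\section{Both tests in negative curvature}\label{sec:hyp}

Let $G$ be a hyperbolic group. We first consider the word problem. We pad the input with trivial letters so that its length is $n=2^h$, with $h\ge1$, and place its letters at the leaves of a complete binary tree. In Section~\ref{sub:taut} we assign to each node $v$ a quasigeodesic word $X_v$ for the product of its leaves. These words are too long to be stored. Sections~\ref{sub:finger} and~\ref{sub:eval} explain how to find the way each of them is assembled from its children without writing it down.

\subsection{Taut words}\label{sub:taut}

Put $K=20\delta$ and use as an alphabet the finite set $B=\{g\in G:|g|\le2K\}$. A word over $B$, drawn from some point of $G$, visits a sequence of \define{vertices}. Those other than the first and the last are \define{inner}. The word is \define{taut} if it has at most one letter, or if all its letters have length at least $K$ and the two neighbours of every inner vertex have product at most $6\delta$ at that vertex. Factors and inverses of taut words are taut. The next lemma is a standard local-to-global argument.

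\begin{lemma}\label{lem:taut}
Let $z_0,\dots,z_m$ be the vertices of a taut word, and let $a<i<b$. Then
\begin{enumerate}
\item[(i)] $\gp{z_a}{z_{i-1}}{z_i}\ge13\delta$ and $\gp{z_b}{z_{i+1}}{z_i}\ge13\delta$,
\item[(ii)] $d(z_a,z_{i+1})\ge d(z_a,z_i)+6\delta$,
\item[(iii)] $\gp{z_a}{z_b}{z_i}\le\gp{z_{i-1}}{z_{i+1}}{z_i}+2\delta\le8\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality of (i) is clear for $i=a+1$. If it holds at $i$, then \eqref{eq:four} gives $\gp{z_a}{z_{i+1}}{z_i}\le7\delta$. This yields (ii) and, by \eqref{eq:sum}, the first inequality of (i) at $i+1$. The second one is symmetric, and (iii) follows from the exchange Property.
\end{proof}

\paragraph{Contacts.}
Let $X$ and $Y$ be nonempty taut words, drawn so that $X$ ends at the point $o$ where $Y$ starts. Let $z_0=o,\dots,z_m$ be the vertices of $X$ read backwards, and let $w_0=o,\dots,w_{m'}$ be those of $Y$. A pair $(i,j)$ is a \define{contact} if $d(z_i,w_j)\le4K$. It is a \define{first contact} if, moreover, $j=0$ or $(i,j-1)$ is not a contact. Note that $(0,0)$ is a first contact. Let $(x,y)$ be a first contact with $x$ maximal.

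\begin{lemma}\label{lem:contact}
For each $i\le x$ there is exactly one first contact $(i,j)$, and there is no contact with $i>x$. Moreover, for all $i,j$,
\[
\gp o{w_j}{z_i}\ge6\delta(i-x)-6K\qquad\text{and}\qquad\gp o{z_i}{w_j}\ge6\delta(j-y)-6K .
\]
\end{lemma}
\begin{proof}
We begin with two observations.

(a) \emph{If $\gp z{w_j}o\ge d(o,z)-9\delta$ for some $j$, then the point $z$ is within $4K$ of a vertex of $Y$.} Indeed, put $r=d(o,z)-9\delta$, so that $d(o,w_j)\ge r$. Let $w$ be the first vertex of $Y$ with $d(o,w)\ge r$. Then $d(o,w)\le r+2K$. By \eqref{eq:sum} and Lemma~\ref{lem:taut}(iii) we have $\gp w{w_j}o\ge r-8\delta$, whence $\gp zwo\ge r-9\delta$. It follows that $d(z,w)\le2K+27\delta\le4K$.

(b) \emph{If $t',t,t''$ are three vertices in this order on a taut word and $z$ is any point, then $\gp szt\le9\delta$ for some $s\in\{t',t''\}$, and $d(t,z)\le d(s,z)$ for this $s$.} The first part follows from \eqref{eq:four} and Lemma~\ref{lem:taut}(iii), and the second from $d(s,t)\ge K>18\delta$.

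By (b), the indices $j$ such that $(i,j)$ is a contact form an interval for each $i$. So each $i$ has at most one first contact, and no $i>x$ has a contact. For $0<i<x$, apply (b) to $o,z_i,z_x$ and the point $w_y$. Either $d(z_i,w_y)\le d(z_x,w_y)\le4K$, or $\gp o{w_y}{z_i}\le9\delta$ and (a) applies to $z_i$ by \eqref{eq:sum}. In both cases $i$ has a contact.

We claim that $\gp{z_i}{w_j}o\le d(o,z_x)+2K$ for all $i,j$. For $i\le x$ this follows from $d(o,z_i)\le d(o,z_x)$. If it failed for some $i>x$, we would have $\gp{z_i}{w_j}o\ge d(o,z_{x+1})$. Since $\gp{z_{x+1}}{z_i}o\ge d(o,z_{x+1})-8\delta$, inequality \eqref{eq:four} and (a) would then give a contact for $x+1$, which is impossible.

The two inequalities now follow from the claim, from \eqref{eq:sum} and Lemma~\ref{lem:taut}(ii), and from $d(o,z_x)\le d(o,w_y)+4K$. (They are trivial when $i\le x+1$ and $j\le y+1$ respectively, which covers one-letter words.)
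\end{proof}

\paragraph{Merging.}
Put $L=h+24$, $i=\min(x+L,m)$ and $j=\min(y+L,m')$. Cut the shortlex geodesic from $z_i$ to $w_j$ into pieces of length $K$, the last piece absorbing the remainder. If this geodesic is shorter than $K$, we keep it as a single, possibly trivial, piece. The resulting word over $B$ is the \define{connector}. It has at most $4L+4$ letters. The \define{merge} of $X$ and $Y$ follows $X$ up to $z_i$, then the connector, then $Y$ from $w_j$ on. It represents the same element as $XY$. Cutting $L$ letters beyond the last contact prevents the constants from drifting under repeated merges.

For a leaf $v$, let $X_v$ be its input letter. For an inner node $v$ with children $v_0,v_1$, let $X_v$ be the merge of $X_{v_0}$ and $X_{v_1}$. These words have $O(n\log n)$ letters.

\begin{proposition}\label{prop:taut}
Every $X_v$ is taut.
\end{proposition}
\begin{proof}
We proceed by induction on the height. In a merge of two taut words, an inner vertex of the result is either an inner vertex of the connector, and we say that it is \emph{born} there, or it is an inner vertex $z_k$ with $k\ge x+L$ or $w_k$ with $k\ge y+L$. By Lemma~\ref{lem:contact}, a vertex $z$ of the latter sort satisfies
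\begin{equation}\label{eq:far}
\gp otz\ge K+h\delta\qquad\text{for every vertex $t$ of the other word.}
\end{equation}

Let $u$ be a node for which the proposition is established. We claim that the endpoints of $X_u$ have product at most $4\delta$ at every inner vertex $z$. In the word where $z$ was born, its neighbours have product $0$, so the endpoints have product at most $2\delta$ by Lemma~\ref{lem:taut}(iii). Each later merge keeps one endpoint and replaces the other one, namely $o$, by a point $t$ satisfying \eqref{eq:far}. There are at most $h$ such merges. By \eqref{eq:four}, each endpoint of $X_u$ is therefore equal to the corresponding original endpoint, or has product at least $K$ with it at $z$. The claim follows from the exchange Property.

Now consider the merge defining $X_v$. If $i=m$ and $j=m'$, it consists of the connector alone and is taut. Otherwise \eqref{eq:far} gives $d(z_i,w_j)\ge K$, so all the letters of $X_v$ have length at least $K$. Only the two ends of the connector remain to be checked. Suppose that $i<m$, put $z=z_i$, and let $z'$ be the next vertex of the connector. We have $\gp{z'}{w_j}z=d(z,z')\ge K$, so $\gp{z'}oz\ge K-\delta$ by \eqref{eq:far}. We also have $\gp{z_{i+1}}{z_m}z\ge13\delta$, and $\gp{z_m}oz\le4\delta$ by the claim. The exchange Property gives $\gp{z_{i+1}}{z'}z\le6\delta$. The other end is symmetric.
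\end{proof}

A taut word with at least two letters has distinct endpoints. Hence \emph{the input is trivial in $G$ if and only if the word at the root consists of the trivial letter alone}.

\subsection{Fingerprints}\label{sub:finger}

Encode the generators of $G$ by distinct binary strings of equal length. To a binary string $c_0\cdots c_{k-1}$ we associate the matrix
\[
\begin{pmatrix}\xi^k&\sum_ic_i\xi^i\\0&1\end{pmatrix}
\]
over $\F_2[\xi]$. This is an injective morphism of monoids. The \define{fingerprint} $\varphi(g)$ of $g\in G$ is the matrix of its shortlex word. The map $\varphi$ is not multiplicative, but on taut words it can be read from a map that is.

\begin{lemma}\label{lem:mu}
There is a morphism $\mu$ from $B^*$ to square matrices of constant size over $\F_2[\xi]$ such that, for taut $U$, the following are fixed $\F_2[\xi]$-linear functions of $\mu(U)$: the fingerprints $\varphi(Ug)$ and $\varphi(U^{-1}g)$ for each $g$ with $|g|\le6K$, and, for each $b\in B$, the bit telling whether $U$ ends with $b$.
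\end{lemma}
\begin{proof}
Fix $g$. By Lemma~\ref{lem:taut}(ii), taut words are uniform quasigeodesics. By the Morse lemma~\cite[III.H.1.7]{BH}, a vertex of $U$ at distance $t$ from its start is within bounded distance of the point at time $\min(t,|Ug|)$ on the shortlex geodesic of $Ug$, and these times do not decrease along $U$.

Consider the finite transducer that reads $U$, guesses a shortlex word, maintains their difference in a fixed ball of $G$, and accepts if the guessed word equals $Ug$ in $G$. It computes a partial function, which is defined on all taut words if the ball is large enough. By Eilenberg's theorem~\cite[\S IV.4]{Ber}, a function computed by a finite transducer is also computed by one that reads one letter per transition, may emit a final output, and has exactly one accepting run on each word of the domain. For this transducer, let $\mu_g(b)$ be the block matrix whose block $(s,s')$ is the sum of the matrices of the outputs of the transitions from $s$ to $s'$ that read $b$. Since the accepting run is unique, $\varphi(Ug)$ is a fixed linear function of $\mu_g(U)$.

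We let $\mu$ be the direct sum of the morphisms $\mu_g$, of the morphisms sending $U$ to the transpose of $\mu_g(U^{-1})$, and of the transition morphism of an automaton that remembers the last letter.
\end{proof}

We shall reduce these matrices modulo an irreducible polynomial $\Pi\in\F_2[\xi]$ of degree $\kappa h$, where $\kappa$ is a large constant. Call $\Pi$ \define{good} if this reduction is injective on the set of fingerprints $\varphi(U^{\pm1}g)$, where $U$ is a factor of some $X_v$ and $|g|\le6K$. This set has $n^{O(1)}$ elements, of degree $n^{O(1)}$. Only $n^{O(1)}$ irreducible polynomials can thus fail to be good, whereas there are at least $n^\kappa/(2\kappa h)$ irreducibles of degree $\kappa h$. We choose $\kappa$ so that
\begin{itemize}
\item more than half of them are good,
\item every $X_v$ has fewer than $n^\kappa-2$ letters, and
\item the fingerprints of words of at most $L$ letters have degree less than $\kappa h$, so that they are not changed by the reduction.
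\end{itemize}
We run the algorithm for every $\Pi$ and return the majority answer. From now on $\Pi$ is fixed.

Let $\KK=\F_2[\xi]/(\Pi)$ and let $\gamma$ generate $\KK^\times$. We store an integer $t$ as $\gamma^t$, so that adding a constant to $t$ is an $\F_2$-linear operation. Finding $\gamma$ and decoding $\gamma^t$ take $O(\log n)$ space by exhaustive search. We view $\mu$ over $\KK$, and we append to each $\mu(b)$ the $1\times1$ block $\gamma$, so that $\mu(U)$ also determines the number of letters of $U$.

Consider a merge. Let $U$ be the suffix of $X$ with $i$ letters and $V$ the prefix of $Y$ with $j$ letters. The pair $(i,j)$ is a contact exactly when $U^{-1}=Vg$ for some $|g|\le4K$. If $V$ ends with $b$, the pair $(i,j-1)$ is a contact exactly when $U^{-1}=Vb^{-1}g$ for some $|g|\le4K$. By Lemma~\ref{lem:mu} there is thus a function $f$, computable in $O(\log n)$ space, such that for good $\Pi$ and every $\theta\in\KK$,
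\begin{equation}\label{eq:f}
f(\mu(U),\mu(V),\theta)=
\begin{cases}
(0,\ 0)&\text{if $(i,j)$ is not a first contact,}\\
(\gamma^i+\gamma^{i+1},\ 0)&\text{if it is one and }\theta\ne\gamma^i,\\
(\gamma^i+\gamma^{i+1},\ \langle j,z_i^{-1}w_j\rangle)&\text{if it is one and }\theta=\gamma^i.
\end{cases}
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is a binary encoding. Let us sum \eqref{eq:f} over all pairs $(i,j)$. By Lemma~\ref{lem:contact} the first component telescopes to $1+\gamma^{x+1}$, which reveals $x$. For $\theta=\gamma^x$, the second component reveals $y$ and $z_x^{-1}w_y$.

\subsection{Computing the merges in small space}\label{sub:eval}

A direct recursion would keep a pair $(i,j)$ at each of the $h$ levels and use $\Theta(\log^2n)$ bits. We instead let all the levels share a few registers, as in~\cite{BC,BCKLS,CM}.

\paragraph{Shared registers.}
Fix $r=O(\log n)$ and a field $\F$ of characteristic two and size $(\log n)^{O(1)}$. A \define{map} is a polynomial map with values in $\F^r$ and a bounded number of arguments in $\F^r$. We consider a family of maps, with names of $O(\log n)$ bits, that are of two kinds.
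\begin{itemize}
\item A \define{basic} map is the multilinear polynomial over $\F_2$ that represents a Boolean function. This function must be computable in $O(\log n)$ space, given the name, the input word and $\Pi$. A basic map has degree $O(\log n)$, and it is bilinear if the Boolean function is.
\item A \define{derived} map is defined as a sum of $(\log n)^{O(1)}$ terms. Each term is a formula of bounded size in the arguments and in other maps of the family, and is computable from the name and its index in $O(\log n)$ space.
\end{itemize}
The \define{depth} of the family is the length of its longest chain of definitions. The following lemma is the method of Cook and Mertz~\cite{CM}, stated for maps with arguments.

\begin{lemma}\label{lem:CM}
If the depth is $O(\log n)$ and every map has total degree at most $|\F|-2$, then any map without arguments can be evaluated in $O(\log n\log\log n)$ space.
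\end{lemma}
\begin{proof}
Let $k$ bound the number of arguments. We use $2k+1$ global registers, each holding a vector of $\F^r$. To \emph{add} a map or a formula means the following. Given argument registers and a distinct output register, all with arbitrary contents, we add its value to the output and restore all the other registers.

A single argument is added directly. A basic map representing the function $\psi$ is added by evaluating $\sum_b\psi(b)\prod_i(1+b_i+\tau_i)$, where $b$ ranges over the Boolean points and $\tau$ lists the arguments. This takes $O(\log n)$ bits of temporary space. A derived map is added term by term.

To add a formula $\Phi(E_1,\dots,E_\ell)$, choose registers $\tau_1,\dots,\tau_\ell$ other than its arguments and its output. For each $\lambda\in\F^\times$ we do the following.
\begin{enumerate}
\item For each $i$, multiply $\tau_i$ by $\lambda$ and add $E_i$ to $\tau_i$.
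\item Add $\Phi(\tau_1,\dots,\tau_\ell)$ to the output.
\item For each $i$, add $E_i$ to $\tau_i$ again and divide $\tau_i$ by $\lambda$.
\end{enumerate}
Step~3 undoes step~1, and the output increases by $\sum_\lambda\Phi(\lambda\tau+E)$. The summand is a polynomial in $\lambda$ of degree at most $|\F|-2$, with constant term $\Phi(E)$. Since $\sum_\lambda\lambda^e$ equals $1$ for $e=0$ and $0$ for $1\le e\le|\F|-2$, the sum is $\Phi(E)$.

A pending call to a derived map only stores the index of its current term, its progress in this term, and a bounded number of scalars and register numbers. This is $O(\log\log n)$ bits. The name of the current map need not be stored, as it can be recomputed from the stack. Both the stack and the registers thus take $O(\log n\log\log n)$ bits.
\end{proof}

We now define three kinds of maps. For each we give its intended value on Boolean arguments and its definition as a polynomial. All Boolean functions are extended by zero to malformed arguments. A \define{guard} is a basic map with Boolean values $0$ and $1$ that tests a stated condition. Products of matrices over $\KK$, and products by a guard, are bilinear basic maps.

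\paragraph{Records.}
Write $X[s,t]$ for the factor of $X$ between positions $s$ and $t$, where position $k$ comes after the first $k$ letters. For an inner node we have
\[
X_v=X_{v_0}[0,a]\cdot C\cdot X_{v_1}[b,|X_{v_1}|],
\]
where $C$ is the connector. The \define{record} $D_v$ is a map without arguments. Its intended value consists of $|X_v|$, $a$, $b$ and $C$, and has $O(\log n)$ bits. The record of a leaf is basic and holds its letter. We postpone the definition of the other records.

Put $a'=a+|C|$ and $\sigma=b-a'$. A position $k$ of $X_v$ is \define{left} if $k\le a$, \define{right} if $k\ge a'$, and \define{middle} otherwise. All these quantities are basic functions of $D_v$. They are constants, and so do not contribute to any degree.

\paragraph{Ranges.}
The map $R_v(s,t)$ has intended value $\mu(X_v[s,t])$. For a leaf it is basic. For an inner node it is a sum of one guarded term for each choice of types (left, middle or right) for $s$ and $t$. This term is a product of three matrices.
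\begin{itemize}
\item The first is $R_{v_0}(s,t)$ if $s$ and $t$ are left, $R_{v_0}(s,a)$ if only $s$ is left, and the identity otherwise.
\item The second is the image under $\mu$ of the part of $C$ between $s$ and $t$. It is a basic function of $s$, $t$ and $D_v$.
\item The third is $R_{v_1}(s+\sigma,t+\sigma)$ if $s$ and $t$ are right, $R_{v_1}(b,t+\sigma)$ if only $t$ is right, and the identity otherwise.
\end{itemize}
In every term, each of $s$ and $t$ is passed to at most one child. By our encoding of integers, it is passed through a linear map. The degree in each argument therefore grows by $O(\log n)$ per level, and $R_v$ has degree $O(\log^2n)$.

\paragraph{Sums over pairs of positions.}
For a function $\psi$ of a matrix, consider the sum over prefixes
\[
T_v(s,t,M)=\sum_{k=s}^t\psi\bigl(M\,\mu(X_v[s,k])\bigr).
\]
We introduce a dummy node $\bot$, with $T_\bot(s,t,M)=\psi(M)$. Sorting the positions $k$ by type, we see that for an inner node $T_v(s,t,M)$ is the sum of the following $O(\log n)$ guarded terms.
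\[
\begin{array}{l|l}
\text{guard}&\text{term}\\\hline
s\text{ and }t\text{ left}&T_{v_0}(s,\,t,\,M)\\
s\text{ left, }t\text{ not left}&T_{v_0}(s,\,a,\,M)\\
k\text{ middle and }s\le k\le t&T_\bot(s,\,t,\,MR_v(s,k)),\quad k=a+1,\dots,a+4L+4\\
s\text{ not right, }t\text{ right}&T_{v_1}(b,\,t+\sigma,\,MR_v(s,a'))\\
s\text{ and }t\text{ right}&T_{v_1}(s+\sigma,\,t+\sigma,\,M)
\end{array}
\]
A leaf has only the terms of the third line, with $k\in\{0,1\}$ and the guard $s\le k\le t$. The node $\bot$ expands to itself. These expansions do not depend on $\psi$. The sums over suffixes, $\sum_k\psi(\mu(X_v[k,t])\,M)$, have the mirror expansions.

Let $u$ and $u'$ be nodes of the same height, where either may also be $\bot$. The map $S_{u,u'}(s,t,M,s',t',M',\theta)$ has intended value
\[
\sum_{k=s}^{t}\ \sum_{k'=s'}^{t'}f\bigl(\mu(X_u[k,t])\,M,\ M'\,\mu(X_{u'}[s',k']),\ \theta\bigr),
\]
where the sum and the factor $\mu(\cdot)$ are omitted on the side of a dummy node. The map $S_{\bot,\bot}$ is the basic map of $f$. The others are defined by expanding \emph{both} sums one step at the same time. This gives $O(\log^2n)$ terms. Each is the product of two guards and of one map $S$ whose indices are children of $u$ and $u'$ or are dummy.

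In every term, each of $M$, $M'$ and $\theta$ is passed on linearly. So all the maps $S$ have degree $O(\log n)$ in these arguments. A position argument is passed on linearly or dropped. Besides, it occurs in a guard and in at most one factor $R$ that multiplies $M$ or $M'$. Its degree thus grows by $O(\log n)+O(\log n)\cdot O(\log^2n)$ per level. Hence $S_{u,u'}$ has degree $O(\log^4n)$.

\paragraph{Definition of the records.}
Let $v$ be an inner node. The lengths $m,m'$ of the words of its children are read from $D_{v_0}$ and $D_{v_1}$. The value $S_{v_0,v_1}(0,m,I,0,m',I,\theta)$ is the sum of \eqref{eq:f} over all pairs. We use it once with $\theta=0$ to find $x$, and once with $\theta=\gamma^x$ to find $y$ and $z_x^{-1}w_y$. This determines the cut vertices $z_i$ and $w_j$.

We then apply $R_{v_0}$ to the factor from $z_i$ to $z_x$, and $R_{v_1}$ to the factor from $w_y$ to $w_j$. These factors have at most $L$ letters, so their shortlex words can be read from their fingerprints. We now hold a word of length $O(\log n)$ for $z_i^{-1}w_j$. Its shortlex form, hence the connector, is found in $O(\log n)$ space by exhaustive search and Dehn's algorithm. Altogether, $D_v$ is a formula of bounded size in basic maps and in the maps $D$, $R$ and $S$ of the children of $v$.

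\subsection{End of the proof of Theorem~\ref{th:hyp}}

\paragraph{The word problem.}
Order the derived maps by height and, within a height, in the order $D,R,S$. Every definition only refers to earlier maps and basic maps, so the depth is at most $3h+O(1)$. All the degrees are $O(\log^4n)$, whether or not $\Pi$ is good, and we choose $\F$ accordingly. By Lemma~\ref{lem:CM}, we can evaluate the record of the root in $O(\log n\log\log n)$ space.

When $\Pi$ is good, induction along the same order shows that every map takes its intended value. Indeed, a term whose guard is zero vanishes whatever its other factors are. The record of the root then tells whether its word is the trivial letter alone. The majority answer over all $\Pi$ is therefore correct.

\paragraph{The conjugacy problem.}
The next lemma is a variant of the classical bound on conjugators in hyperbolic groups~\cite[III.$\Gamma$.2]{BH}.

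\begin{lemma}\label{lem:short}
If two nonempty words of length at most $n$ are conjugate in $G$, then some rotations of them are conjugate by an element of length $O(\log n)$.
\end{lemma}
\begin{proof}
Choose rotations $u,u'$ and an element $g$ with $g^{-1}ug=u'$ so that $|g|$ is minimal. Let $\alpha$ be the path spelling $\cdots uuu\cdots$ through $1$, and let $\alpha'$ be the path spelling $\cdots u'u'u'\cdots$ through $g$. Both are invariant under $u$. Any path from a vertex of $\alpha$ to a vertex of $\alpha'$ conjugates a rotation of $u$ to a rotation of $u'$, so $d(\alpha,\alpha')=|g|$. Let $g_t$ be the vertex at time $t$ on a geodesic from $1$ to $g$. Then $g_t$ and $ug_t$ are both at distance $t$ from $\alpha$ and $|g|-t$ from $\alpha'$.

By~\cite[III.H.1.6]{BH}, the geodesics from $1$ to $u$ and from $g$ to $ug$ stay within $\ell=\delta\log_2n+1$ of $\alpha$ and $\alpha'$ respectively. Geodesic quadrilaterals are $2\delta$-slim. So for $\ell+2\delta<t<|g|-\ell-2\delta$, the vertex $g_t$ is within $2\delta+1$ of some $ug_{t'}$. Comparing distances to $\alpha$ gives $|t-t'|\le2\delta+1$, whence $|g_t^{-1}ug_t|\le4\delta+2$. These conjugates of $u$ are pairwise distinct, since otherwise we could cut a segment out of $g$. Hence $|g|\le2\ell+O(1)$.
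\end{proof}

We enumerate the rotations and the conjugators of Lemma~\ref{lem:short} in $O(\log n)$ space, and solve the word problem for each choice. This proves Theorem~\ref{th:hyp}.\qed

\medskip
The complexity of both homotopy tests on nonpositively curved square complexes is thus determined. In negative curvature our bound misses logarithmic space by a factor $\log\log n$. The same factor appears in the tree evaluation algorithm of Cook and Mertz, and we have not been able to remove it. Whether the word problem of every hyperbolic group can be solved in logarithmic space remains open.

\end{document}
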